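\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\g{\mathfrak g}\def\k{\mathfrak k}\def\a{\mathfrak a}
\def\m{\mathfrak m}\def\h{\mathfrak h}\def\n{\mathfrak n}
\def\U{{\cal U}}\def\A{{\cal A}}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\rad{\mathop{\rm rad}\nolimits}\def\tr{\mathop{\rm tr}\nolimits}
\def\Ad{\mathop{\rm Ad}\nolimits}\def\re{\mathop{\rm Re}\nolimits}

\title{Elliptic Quantum Systems Related to Symmetric Spaces,\\
and Monodromy of Opers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Olshanetsky and Perelomov [1] derived the quantum systems with rational,
hyperbolic and trigonometric potentials, at special (``group'') values of the
coupling constants, from Laplace operators on symmetric spaces. This also
solves the spectral problem: the Harish-Chandra isomorphism expresses the
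eigenvalues of all the integrals of motion through the exponents of the wave
function. The elliptic systems (type IV in [1]) were left out, and it was
suggested in [2] that they should come from Kac--Moody algebras.

The elliptic systems are now known to be integrable for all root systems
[3,4]. For them the counterpart of the Harish-Chandra isomorphism is the
transcendental relation between the eigenvalues and the Bloch multipliers of
the wave function. It is known at integer couplings, where the systems are of
finite-gap type [5,6]. At other couplings one has perturbation series [7].
Gauge theory and conformal field theory suggest that such a relation should
be given by the monodromy of an ordinary differential equation, an oper
[8,9]; see [10] for the Toda chain and [11] for elliptic systems of rank one.
To our knowledge no such equation has been found for any exceptional root
system at a non-integer coupling.

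In this paper we determine this relation for every symmetric space $G/K$. We
construct an oper
\be
\nabla=\partial_z+p_{-1}+\sum_{j=1}^{\ell}L_j(z)\,p_j
\ee
for the Langlands dual group $G^\vee$. Its coefficients $L_j(z)$ are elliptic
functions whose values are integrals of motion, so each joint eigenvalue $E$
gives an ordinary differential equation $\nabla_E$. Our main result (Theorem 2
and Corollary 1) is that {\em along every primitive period, the Bloch
multiplier of a joint eigenfunction is conjugate to the semisimple part of the
monodromy of $\nabla_E$}. This holds for all eigenvalues and all period
lattices, and one oper serves all the periods.

The split spaces give in this way the complete Bloch variety for every
reduced root system, including $E_8$, at the coupling
$g_\alpha^2=-|\alpha|^2/8$. With nontrivial representations of the isotropy
algebra the theorem also covers matrix systems, and the systems $A_n$ and
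$BC_n$ with arbitrary couplings. For the exceptional root systems we reach
only the group values; other couplings remain open.

Radial parts for affine algebras were introduced in [12] in the group case and
computed in [13] for the Chevalley involution of $\widehat{sl}_2$; the
finite-dimensional theory with spins is developed in [14]. The use of the
center at the critical level to produce commuting operators goes back to
[15,16]. Sections 3 and 4 adapt these ideas. The main step is an identity for
the trace of the monodromy in a completed enveloping algebra (Sec.~5). It is
related to the results of [18] on central characters of Iwahori-equivariant
modules. We apply it to asymptotic coefficients of eigenfunctions, in the
manner of Casselman and Mili\v ci\'c [19].

\section{Elliptic Systems Related to Symmetric Spaces}

Let $\g=\k+\mathfrak p$ be the complexified Cartan decomposition of an
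irreducible symmetric space of noncompact type, and $\theta$ the involution.
Let $\a\subset\mathfrak p$ be a Cartan subspace, $r=\dim\a$, and $\m$ the
centralizer of $\a$ in $\k$. We write $R$ for the restricted root system, $W$
for its Weyl group, $\g_\alpha$ for the root spaces, $m_\alpha=\dim\g_\alpha$,
and $\g_0=\m+\a$. The scalar product is one half of the Killing form, so that
\be
\sum_{\alpha\in R_+}m_\alpha\,\alpha(h)^2=(h,h),\qquad h\in\a .
\ee
In each $\g_\alpha$ we choose a basis $X_{\alpha,a}$ with
$(X_{\alpha,a},\theta X_{\alpha,b})=-\delta_{ab}$.

Let $\h\supset\a$ be a Cartan subalgebra of $\g$, with positive roots
compatible with $R_+$ and half-sum $\rho$. Let $Q^\vee\subset\h$ be the coroot
lattice of $\g$. For $\nu\in Q^\vee$ we put
$\bar\nu=\frac12(\nu-\theta\nu)\in\a$; the number $2\rho(\bar\nu)$ is an
integer. Let $G^\vee$ be the adjoint group of the Langlands dual algebra. Its
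Cartan subalgebra is $\h^*$, its maximal torus is
$T^\vee={\rm Hom}(Q^\vee,\C^*)$, and the weights of its representations lie in
$Q^\vee$. In (1), $p_{-1}+\sum\C p_j$ is the Kostant slice, and
$d_1,\dots,d_\ell$ will denote the corresponding degrees of invariants.

Let $\Lambda\subset\C$ be a lattice with half-periods $c_0=0,c_1,c_2,c_3$ and
Weierstrass functions $\sigma,\zeta,\wp$. To each $c_i$ we attach a
$\k$-module $V_i$, subject to two conditions.
\begin{description}
\item[1.] $V_1,V_2,V_3$ are one-dimensional, and $\m$ acts on them by zero.
\item[2.] $0<\dim V_0^{\m}<\infty$, and the Casimir element of $\k$ is scalar
on $V_0$.
\end{description}
Put $V=\bigotimes V_i$. For $X\in\g$ let $X^{(i)}$ be the action of
$X+\theta X$ on the factor $V_i$. Put $X^{[0]}=\sum_jX^{(j)}$ and
$X^{[i]}=2X^{(0)}+2X^{(i)}-X^{[0]}$ for $i=1,2,3$. On functions of $x\in\a$
with values in $V^{\m}$ we consider the Hamiltonian
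\be
H=-\frac12\Delta+4\sum_{\alpha\in R_+}g_\alpha^2\,\wp(2\alpha(x))
-\frac14\sum_{\alpha\in R_+}\sum_{i=0}^3\sum_a
\big(X_{\alpha,a}^{[i]}\big)^2\,\wp(\alpha(x)+c_i),
\ee
where $g_\alpha^2=\frac18m_\alpha(m_\alpha+2m_{2\alpha}-2)|\alpha|^2$. In the
{\em spherical case}, when all $V_i$ are trivial, this is the system of type
IV with the group values of [1].

Let $\omega$ be a primitive period. Complete it to a basis $\omega,\omega'$ of
$\Lambda$ with ${\rm Im}(\omega/\omega')>0$.

{\bf Definition 1.} {\em The tube ${\cal T}_\omega$ is the set of $x\in\a$
such that $2\alpha(x)$ lies in the open strip $\R\omega+(0,1)\omega'$ for all
$\alpha\in R_+$.}

The lattice $Q^\vee$ acts on functions in the tube by
\be
(T_\nu\Psi)(x)=(-1)^{2\rho(\bar\nu)}\,\Psi(x+\omega\bar\nu).
\ee

{\bf Definition 2.} {\em A nonzero function $\Psi$, holomorphic in
${\cal T}_\omega$, is a Bloch function with multiplier $\mu\in T^\vee$ if
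$T_\nu\Psi=\mu(\nu)\Psi$ for all $\nu\in Q^\vee$.}

In calculations we rescale $z$ and $x$ so that $\omega=2\pi i$ and
$\omega'=2\delta$, $\re\delta>0$. We number the half-periods so that
$c_1=\pi i$, $c_2=\delta$, $c_3=\delta+\pi i$. Let $\alpha_1,\dots,\alpha_r$
be the simple roots and $\tilde\alpha$ the highest root of $R$. Put
\be
q=e^{-\delta},\qquad y_0=q\,e^{\tilde\alpha(x)},\qquad
y_i=e^{-\alpha_i(x)}\quad(1\le i\le r).
\ee
The tube is then given by $|y_i|<1$, $0\le i\le r$.

\section{The Mapping $\rad$}

Let $\U$ be the enveloping algebra of the affine algebra at the critical level:
\[
[X_n,X'_m]=[X,X']_{n+m}-n\,\delta_{n,-m}(X,X').
\]
For $X\in\g_\alpha$, $\alpha\in R\cup\{0\}$, we assign to $X_n$ the weight
$\beta=\alpha(x)+n\delta$. It is positive if $n>0$, or if $n=0$ and
$\alpha\in R_+$; then $e^{-\beta}$ is a monomial in the $y_i$. The elements of
positive and of negative weight span subalgebras $\hat\n_R^{\pm}$. Let
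$u\mapsto\tilde u$ be the automorphism of $\U$ that multiplies $X_n$ by
$e^\beta$.

The elements $Y=X_n+(\theta X)_{-n}$ span a Lie algebra $\hat\k$. It has two
commuting actions on $V$:
\[
Y^L=X^{(0)}+(-1)^nX^{(1)},\qquad Y^R=X^{(2)}+(-1)^nX^{(3)}.
\]

{\bf Lemma 1.} {\em There is a unique linear mapping $\rad$ from $\U$ to
differential operators in the tube with coefficients in
${\rm Hom}(V^{\m},V)$ such that $\rad(1)=1$ and, for $Y\in\hat\k$, $h\in\a$,}
\be
\rad(Yu)=Y^L\rad(u),\quad \rad(u\tilde Y)=-Y^R\rad(u),\quad
\rad(uh)=\partial_h\circ\rad(u).
\ee
{\em It has the following properties.}
\begin{description}
\item[1.] {\em The coefficients of $\rad(u)$ are holomorphic in the polydisc
$|y_i|<1$.}
\item[2.] {\em If $u_+\in U(\hat\n_R^+)$ has weight $\gamma$, then
$\rad(uu_+)$ is divisible by $e^{-\gamma}$.}
\item[3.] {\em $\rad(u)$ commutes with the translations by $2\pi i\bar\nu$,
$\nu\in Q^\vee$.}
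\end{description}
Here and below, coefficients depending on $x$ are taken out of $\rad$ to the
left.

{\bf Proof.} In the tube we have $\re\beta\ne0$ for every nonzero weight, and
\be
\tilde Y-e^{-\beta}Y=(e^\beta-e^{-\beta})X_n .
\ee
Hence the loop algebra is the sum of $\hat\k$, $\a$ and the image of $\hat\k$
under the tilde, and the two copies of $\hat\k$ meet in $\m$. By the
Poincar\'e--Birkhoff--Witt theorem, $\U$ is spanned by the products
$u_1p\,\tilde u_2$ with $u_1,u_2\in U(\hat\k)$, $p\in S(\a)$. The only
relations are those that move $\m$ from $u_1$ to $u_2$. We set
$\rad(u_1p\,\tilde u_2)=u_1^L(u_2^*)^R\,p(\partial)$, where $*$ is the
antipode. This respects the relations, because $\m$ kills $V^{\m}$. The first
two formulas in (6) are clear. The third follows by differentiating the
definition, since $\partial_h\tilde u_2=[h,\tilde u_2]$.

From (6) and (7) we get, for $\beta\ne0$,
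\be
\rad(uX_n)=\frac{\rad([Y,u])-(Y^L+e^\beta Y^R)\rad(u)}{e^{2\beta}-1}.
\ee
Also $\rad(uX_0)=0$ for $X\in\m$. These formulas and the last formula in (6)
lower the number of factors. This proves uniqueness. It also proves property 1,
since the coefficients in (8) are holomorphic in $y$ for either sign of $\beta$.

Write $u_+$ as a sum of products $u_-p\,u_2$ with $u_-\in U(\hat\n_R^-)$,
$p\in S(\a)$, $u_2\in U(\hat\k)$. The tilde multiplies a homogeneous $u_-$ by a
monomial in $y$. Hence $e^\gamma\rad(uu_+)=\rad(u\tilde u_+)$ is holomorphic in
$y$, which is property 2.

Finally, $\Ad e^{2\pi i\bar\nu}=\Ad e^{2\pi i(\bar\nu-\nu)}$ and
$\bar\nu-\nu\in\m$. This automorphism preserves $\hat\k$ and the character
$Y^R$. So the translated mapping satisfies (6), and property 3 follows from
uniqueness. $\square$

By property 2, $\rad$ extends to the completion of $\U$ with respect to the
left ideals generated by the $X_n$, $n\ge N$. The coefficients are then formal
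series in $y$. Let $S$ be a central element of the completion. Then $\rad(S)$
takes values in $V^{\m}$, and the mapping $u\mapsto\rad(uS)$ satisfies (6),
hence (8). Therefore
\be
\rad(uS)=\rad(u)\rad(S).
\ee
In particular, the radial parts of central elements commute.

The simplest central element is
$\Omega=\sum_aJ_{a,0}J^a_0+2\sum_{n>0}\sum_aJ_{a,-n}J^a_n$, where $J_a,J^a$
are dual bases of $\g$. Put
\be
\xi=\prod_{\alpha\in R_+}\Big(e^{\alpha(x)}\prod_{n\ge0}
(1-q^{2n}e^{-2\alpha(x)})(1-q^{2n+2}e^{2\alpha(x)})\Big)^{m_\alpha/2}.
\ee
This is $e^{\rho(x)}$ times a holomorphic unit in $y$.

{\bf Lemma 2.} $\ \xi\rad(\Omega)\,\xi^{-1}=-2H+{\rm const}$.

{\bf Proof.} Up to the Casimir element of $\m$, whose radial part is zero,
\[
\Omega=\Omega_{\a}+2\rho|_{\a}-2\sum_{\beta>0}\sum_a
(\theta X_{\alpha,a})_{-n}(X_{\alpha,a})_n ,
\]
where $\a^*$ is identified with $\a$. For $X=X_{\alpha,a}$ we have
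$[X_n,(\theta X)_{-n}]=n-\alpha$. Applying (8) twice, we obtain
\[
\rad\Omega=\Delta+2\partial_\rho
+\sum_{\beta>0}\sum_a\left(\frac{2(\partial_\alpha-n)}{e^{2\beta}-1}
+\frac{(Y^L+Y^R)^2}{8\sinh^2(\beta/2)}
-\frac{(Y^L-Y^R)^2}{8\cosh^2(\beta/2)}\right).
\]
The weights with $\alpha=0$ contribute a constant. We sum the last two terms
over even and over odd $n$ by the formula
$\sum_{n\in\Z}\sinh^{-2}(s+n\delta)=4\wp(2s)+{\rm const}$. The result is $-2$
times the last term of (3), plus a constant matrix. This matrix is a
combination of the Casimir elements of $\k$ and $\m$ in the $V_i$, so it is
scalar on $V^{\m}$.

The remaining terms are
$\Delta+2(\nabla\log\xi,\nabla)-2\partial_\delta\log\xi$. After conjugation
they become $\Delta-F$, where $F=(\Delta\xi+2\partial_\delta\xi)/\xi$. Let
$b\in\a$ satisfy $\alpha(b)\in\Z$ for all $\alpha\in R$. By (2), the shift
$x\to x+\delta b$ multiplies $\xi$ by $e^{(b,x)+\delta(b,b)/2}$, up to a
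constant factor. Direct substitution shows that $F$ does not change. It is
also invariant under $x\to x+\pi ib$ and under $W$. Hence $F$ is even with
respect to each of its polar hyperplanes.

Near a generic point of such a hyperplane
$s=\alpha(x)-{\rm const}=0$, the function $\xi$ is $s^{m/2}$ times a unit,
where $m$ is the sum of the multiplicities of the factors vanishing there. So
the polar part of $F$ is $\frac m2(\frac m2-1)|\alpha|^2s^{-2}$. The function
$8\sum g_\alpha^2\wp(2\alpha(x))$ has the same polar parts and periods. The
difference is holomorphic on a compact torus, hence constant. $\square$

\section{Algebra of Integrals of Motion}

We first recall the description of the center. Put $X(z)=\sum_nX_ne^{-nz}$. To
each vector $A$ of the vacuum module there corresponds a field $A[z]$, defined
by $1[z]=1$ and
\be
(X_{-n}A)[z]=\mathop{\rm Res}_{z'=z}\,(z'-z)^{-n}X(z')\,A[z].
\ee
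Let $M$ be the Fock module of the $\beta\gamma$-system
$a_\varepsilon,a^*_\varepsilon$, where $\varepsilon$ runs over the positive
roots of $(\g,\h)$. Let $B$ be a commutative algebra and
$\chi(z)=\sum\chi_ne^{-nz}$ a finite sum with $\chi_n\in\h^*\otimes B$. Then
$M\otimes B$ is a $\U$-module, the Wakimoto module $M_\chi$ ([17], Sec.~6.1).

We use the theorem of Feigin and Frenkel ([16]; [17], Theorems 4.3.2, 4.3.6
and 8.3.3). It does not depend on the coordinate, and in the coordinate $z$ it
reads as follows.

{\em The vacuum module contains $G[[t]]$-invariant vectors $S_1,\dots,S_\ell$
of degrees $d_j$. Up to terms with fewer factors, $S_j$ is a basic invariant
polynomial $P_j$ of $\g$ in the $X_{-1}$. The coefficients of
$S_j[z]=\sum S_{j,n}e^{-nz}$ are central. On $M_\chi$ they act by elements of
$B$, and the connection $\partial_z+p_{-1}+\sum S_j[z]p_j$ is gauge
equivalent, by a unipotent transformation polynomial in $e^{\pm z}$, to}
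\be
\partial_z+p_{-1}-\rho-\chi(z).
\ee

We define the coefficients of the oper (1) by
\be
L_j(z)=\xi\,\rad(S_j[z])\,\xi^{-1}.
\ee
To calculate them, put $\eta=\zeta(\pi i)/\pi i$ and, for $X\in\g_\alpha$,
\be
\bar X(z)=e^{2\eta\alpha(x)z}X(z)-2\eta\,(x,X).
\ee
For $u=X^1(z_1)\cdots X^s(z_s)$ let $\bar u$ be the product of the
$\bar X^j(z_j)$, and put $\langle u\rangle=\xi\rad(\bar u)\xi^{-1}$. Let
$u_j[X]$ be $u$ with $X^j$ replaced by $[X,X^j]$, and let $u_{\hat\jmath}$ be
$u$ with the $j$th factor omitted. Finally, put
\[
k_\alpha(z)=\frac{\sigma(z+2\alpha(x))}{\sigma(z)\,\sigma(2\alpha(x))},\qquad
k_0(z)=\zeta(z),\qquad
\bar\xi=\prod_{\alpha\in R_+}\sigma(2\alpha(x))^{m_\alpha/2}.
\]

{\bf Lemma 3.} {\em The series $\langle u\rangle$ converges for
$0>\re z_1>\dots>\re z_s>-\re\delta$. It continues to a meromorphic function of
$x$ and the $z_j$, symmetric in the factors of $u$. Let $X$ lie in $\a$, in
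$\m$, or in $\g_\alpha$ with $\alpha\in R$, and put $\alpha=0$ in the first
two cases. Then}
\begin{align}
\langle uX(z)\rangle={}&(\partial_X-\partial_X\log\bar\xi)\langle u\rangle
-\sum_{i=0}^3e^{2\alpha(x)\zeta(c_i)}k_\alpha(z-c_i)\,X^{(i)}\langle u\rangle
\nonumber\\
&+\sum_j\Big(k_\alpha(z-z_j)\langle u_j[X]\rangle
+k_\alpha(z+z_j)\langle u_j[\theta X]\rangle\Big)\\
&+\sum_j\Big((X,X^j)\,k'_\alpha(z-z_j)-(\theta X,X^j)\,k'_\alpha(z+z_j)\Big)
\langle u_{\hat\jmath}\rangle .\nonumber
\end{align}
{\em The first term is present only for $X\in\a$, and $\zeta(c_0)$ is read as
$0$.}

{\bf Proof.} We write $\alpha$ for $\alpha(x)$. Put
$K_\alpha(z)=\sum_ne^{-nz}/(e^{2\alpha+2n\delta}-1)$, omitting $n=0$ if
$\alpha=0$. The series converges for $-2\re\delta<\re z<0$, and Kronecker's
formula gives
\[
K_\alpha(z)=e^{-2\eta\alpha z}k_\alpha(z)\quad(\alpha\ne0),\qquad
K_0(z)=\zeta(z)-\eta z+\tfrac12 .
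\]
Multiply (8) by $e^{-nz}$ and sum over $n$, using
$[X_n,X'(z')]=e^{nz'}([X,X'](z')-n(X,X'))$. We obtain a recursion for
$\rad(u)$ of the form (15). It has $K_\alpha$ in place of $k_\alpha$, no term
with $\bar\xi$, and the factors $1,1,e^\alpha,e^\alpha$ in the sum over $i$.
Convergence and continuation follow by induction. Symmetry follows because
$(e^z-e^{z'})^2[X(z),X'(z')]=0$. It remains to check that the substitution
(14) removes $\eta$.

Let $\alpha\ne0$, and multiply the recursion by $e^{2\eta\alpha z}$. We have
$e^{2\eta\alpha z}K'_\alpha=k'_\alpha-2\eta\alpha k_\alpha$. The extra term
cancels the constant in (14) for $[X,X^j]$, since
$(x,[X,X^j])=\alpha\,(X,X^j)$. The same happens for $\theta X$. The factors in
the sum over $i$ take the stated form because $2\zeta(\delta)=2\eta\delta+1$.

Let $X\in\m$. The terms containing $\frac12-\eta z$ cancel by the identity
\be
2\sum_j\rad(u_j[X])=X^{(0)}\rad(u),
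\ee
which follows from (6). The constants in the two terms with $K_0'$ cancel each
other.

Let $X=h\in\a$, and let $X^j$ have weight $\alpha^j$. The terms containing
$\eta$ are the radial part of
$\sum_j2\eta\big(z_j\alpha^j(h)\bar u-(h,X^j)\bar u_{\hat\jmath}\big)
=\partial_h\bar u$. They combine with the first term to give
$\partial_h\circ\rad(\bar u)$. By (2) we have
$\xi={\rm const}\cdot\bar\xi\,e^{-\eta(x,x)}$, so
$\xi\partial_h\xi^{-1}=\partial_h-\partial_h\log\bar\xi+2\eta(x,h)$. The last
term cancels the constant in $\bar h(z)$. $\square$

{\bf Theorem 1.}
\begin{description}
\item[1.] {\em The series {\rm(13)} converge for $-\re\delta<\re z<0$ to
elliptic functions of $z$. Their poles lie at the half-periods and have order
at most $d_j$. They do not depend on the choice of a basis of $\Lambda$.}
\item[2.] {\em The operators $L_j(z)$ generate a commutative algebra $\A$. It
contains $H$ and commutes with the operators {\rm(4)} for every $\omega$. The
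symbol of $L_j(z)$ in degree $d_j$ is the restriction of $P_j$ to $\a$.}
\item[3.] {\em In the spherical case $\A$ lies in the algebra $\tilde S$ of all
operators with meromorphic coefficients that commute with $H$, with $W$ and
with all the operators {\rm(4)}. If the restrictions of the $P_j$ generate
$S(\a)^W$, then $\A=\tilde S$.}
\end{description}
The last condition holds for all spaces except $EIII$, $EIV$, $EVII$, $EIX$
[20].

{\bf Proof.} By (11), $\rad(S_j[z])$ is a sum of iterated residues of the
functions $\rad(u)$. This holds for each Taylor coefficient in $y$. These
functions are holomorphic in $y$, and residues commute with Taylor expansion,
so the formal series converge.

Near the point $z$, the substitution (14) is the action on the currents of the
element $\exp(2\eta(z+t)x)$ of $G[[t]]$. It fixes $S_j$. Hence $L_j(z)$ is the
same sum of residues of the functions $\langle u\rangle$. These are determined
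by (15), which involves only $\Lambda$ and the $V_i$. Under a simultaneous
rescaling of $z$, $x$ and $\Lambda$, formula (15) is homogeneous, $L_j$ has
degree $-d_j$, and (1) changes by a constant gauge transformation. So the oper
does not depend on the basis.

By (15) and (16), a shift of $z$ by $\omega\in\Lambda$ multiplies
$\langle uX(z)\rangle$ by $e^{2\alpha(x)\eta_\omega}$, where
$\eta_\omega=\zeta(z+\omega)-\zeta(z)$. By symmetry the same holds for each
factor. Since $S_j$ has weight zero, $L_j$ is elliptic. Formula (15) shows that
poles occur only at half-periods. If $s$ points approach a half-period at a
common rate $\epsilon$, then $\langle u\rangle=O(\epsilon^{-s})$. Together with
(11) this bounds the order of the pole by $d_j$.

Assertion 2 follows from (9), Lemma 2 and property 3 of Lemma 1. The sign in
(4) is the multiplier of $\xi$. The symbol is read off from the first term of
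(15).

The recursion (15) is equivariant under the normalizer of $\a$ in $K$, which
fixes the $S_j$. Hence $\A\subset\tilde S$. The leading coefficients of an
operator commuting with $H$ are polynomials in $x$ (Berezin's lemma [21], used
in the same way in [1]). For an element of $\tilde S$ they are periodic, hence
constant, and they define an element of $S(\a)^W$. Subtracting an element of
$\A$ with the same symbol and using induction on the order, we get
$\A=\tilde S$. $\square$

\section{The Trace of the Monodromy as a Central Element}

Let $\pi$ be a finite-dimensional representation of $G^\vee$, with weight
multiplicities $n_\nu$. Consider the connection
$\partial_z+p_{-1}+\sum v_{j,n}e^{-nz}p_j$ with commuting coefficients.
Expanding its monodromy along $z\to z+2\pi i$ in iterated integrals, we get
\be
\tr_\pi({\rm monodromy})=\sum_{\bf m}f_{\bf m}(v_{1,0},\dots,v_{\ell,0})\,
v^{\bf m}.
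\ee
Here $v^{\bf m}$ are monomials in the $v_{j,n}$ with $n\ne0$, and the
$f_{\bf m}$ are entire. The trace is invariant under shifts of $z$, so in each
monomial the indices $n$ add up to zero. Let $Z_\pi$ be the series (17) with
$S_{j,n}$ in place of $v_{j,n}$.

In this section $\U$ is graded by the affine root lattice of $(\g,\h)$, with
imaginary root $\delta$, and $\hat\n^\pm$ are the corresponding nilpotent
subalgebras. We call a vector $v$ of a $\U$-module {\em admissible} if
$\dim U(\h)v<\infty$ and $U(\hat\n^+)_\gamma\,v=0$ for all but finitely many
$\gamma$. The degree zero part of $\U$ then generates from $v$ a
finite-dimensional space. The $S_{j,0}$ and the monomials $S^{\bf m}$ act on
this space, and almost all $S^{\bf m}$ act by zero. Thus $Z_\pi v$ is defined.

{\bf Proposition 1.} {\em For every admissible vector $v$,}
\be
Z_\pi v=\sum_\nu n_\nu\,e^{2\pi i\nu}\,v ,
\ee
{\em where $\nu\in Q^\vee$ acts as an element of $\h$.}

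{\bf Proof.} Let $D$ be the difference of the two sides. Choose bases
$u^\pm_{\gamma,a}$ of $U(\hat\n^\pm)_{\pm\gamma}$. Consider the quotient of $\U$
by the left ideal generated by the $U(\hat\n^+)_\gamma$ with $\gamma$ of height
greater than $N$. Its degree zero part is a free right $U(\h)$-module of finite
rank, with basis $u^-_{\gamma,a}u^+_{\gamma,b}$. Central elements of degree
zero act on it by matrices with polynomial entries, and entire functions of
them by matrices with entire entries. Applying $D$ to the class of $1$ and
letting $N$ grow, we find entire functions $f^\gamma_{ab}$ on $\h^*$ such that
\be
Dv=\sum_{\gamma,a,b}u^-_{\gamma,a}u^+_{\gamma,b}\,f^\gamma_{ab}\,v
\ee
for all admissible $v$. We must show that these functions vanish.

Let $\chi_0=\lambda\in\h^*$. Take the components of $\chi_n$, $n\ne0$, to be
variables of degree $n\delta$. Let $B$ be the polynomial algebra in these
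variables, modulo the monomials $\chi_{n_1}\cdots\chi_{n_s}$ for which
$\sum|n_i|$ exceeds a large bound. Then $M_\chi=M\otimes B$ is graded and all
its vectors are admissible. The connection (12) is triangular, so the trace of
its monodromy is $\sum n_\nu e^{2\pi i\lambda(\nu)}$. The weights of $M_\chi$
differ from $\lambda$ by elements of the root lattice. Hence $D=0$ on $M_\chi$.

We need two nondegeneracy properties of $M_\chi$. Let $|0\rangle$ be the vacuum
of $M$ and $\langle0|$ the corresponding coordinate. For a fixed $\gamma$ and
generic $\lambda$, we claim that the following mappings are bijective:
\begin{align*}
U(\hat\n^-)_{-\gamma}&\to(M\otimes\C[\chi_{<0}])_{-\gamma},&
u&\mapsto u|0\rangle\bmod\chi_{>0},\\
U(\hat\n^+)_{\gamma}&\to(M^*\otimes\C[\chi_{>0}])_{\gamma},&
u&\mapsto\langle0|u\bmod\chi_{<0}.
\end{align*}
The dimensions agree, and the determinants are polynomials in $\lambda$. The
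currents have the form ([17], Sec.~6.1)
\begin{align*}
e_\varepsilon&=a_\varepsilon+\textstyle\sum P(a^*)\,a,\qquad
h=\chi(h)-\sum\varepsilon(h)\,a^*_\varepsilon a_\varepsilon,\\
f_\varepsilon&=\chi(\varepsilon^\vee)\,a_\varepsilon^*
+\textstyle\sum P'(a^*)\,a+\sum P''(a^*)\,\partial a^*+\sum P'''(a^*)\,\chi,
\end{align*}
where the polynomials $P,P'$ have no constant terms and $P'''$ has no terms of
degree less than two. Replace $\lambda$ by $s^2\lambda$, and rescale
$a\to sa$, $a^*\to a^*/s$, $\chi_n\to s\chi_n$ ($n\ne0$). As $s\to\infty$, the
generators of $\hat\n^\pm$ divided by $s$ tend to $a_{\varepsilon,n}$,
$\chi_n(h)$ and $\lambda(\varepsilon^\vee)a^*_{\varepsilon,n}$. For regular
$\lambda$ the limiting mappings take monomial bases to monomial bases. This
proves the claim.

Suppose now that $\gamma$ has minimal height among those with $f^\gamma\ne0$.
Take a monomial $m\in M$ and a monomial $\chi^+$ in the $\chi_{>0}$ with
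$\deg\chi^+-\deg m=\gamma$. Take also a monomial $m'\chi^-$ of degree $-\gamma$
in $M\otimes\C[\chi_{<0}]$. We compute the coefficient of $m'\chi^-\chi^+$ in
$Dm=0$ from (19).

A term $m''\chi_1^+\chi_1^-$ of $u^+_{\gamma',b}\,m$ can contribute only if
$\chi_1^+$ divides $\chi^+$. In that case
\[
\gamma-\gamma'=(\deg\chi^+-\deg\chi_1^+)-\deg m''-\deg\chi_1^-,
\]
and each of the three summands is a sum of positive roots or zero. By
minimality $\gamma'=\gamma$, $m''=|0\rangle$, $\chi_1^+=\chi^+$ and
$\chi_1^-=1$. The vector $m$ has weight $\lambda-\gamma|_{\h}$. Thus the matrix
$f^\gamma(\lambda-\gamma|_{\h})$, multiplied on the two sides by the matrices
of the two mappings above, is zero. So $f^\gamma$ vanishes at a generic point,
a contradiction. $\square$

\section{Bloch Functions and Monodromy}

For a character $E$ of $\A$, let $\nabla_E$ be the connection (1) with
coefficients $E(L_j(z))$. Let $M_\omega(E)\in G^\vee$ be its monodromy along
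$z\to z+\omega$ on the line $\R\omega-\frac14\omega'$. It is defined up to
conjugacy.

{\bf Theorem 2.} {\em Let $\omega$ be any primitive period, and let $\Psi$ be a
joint eigenfunction of $\A$ with eigenvalue $E$, holomorphic in
${\cal T}_\omega$. Then for every representation $\pi$ of $G^\vee$,}
\be
\sum_\nu n_\nu\,T_\nu\Psi=\tr_\pi M_\omega(E)\cdot\Psi .
\ee

{\bf Proof.} By Theorem 1 we may take $\omega=2\pi i$. We work with
$\psi=\xi^{-1}\Psi$ and the operators $\rad(S_{j,n})$. On $\psi$ the operator
$T_\nu$ is the plain translation by $2\pi i\bar\nu$. We first put the
eigenfunctions into a holomorphic family, and then prove (20) to all orders at
$q=0$.

The restrictions of the $P_j$ to $\a$ have no common zero except $0$. Hence
there are polynomials $I_1,\dots,I_r$ in the $\rad(S_{j,0})$ whose symbols form
a homogeneous system of parameters of $S(\a)$. Let $b_1=1,b_2,\dots$ be a
homogeneous basis of $S(\a)$ over the algebra of these symbols. Every
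differential operator with matrix coefficients holomorphic in $y$ is uniquely a
combination, with such coefficients, of the products
$b_k(\partial)I_1^{i_1}\cdots I_r^{i_r}$. So the system $I_i\psi=e_i\psi$ is
equivalent to an integrable system
\be
\partial_h\Phi=A_h(y,e)\,\Phi,\qquad \Phi=(b_k(\partial)\psi)_k,
\ee
where $A_h$ is holomorphic in the polydisc and polynomial in $e\in\C^r$.

The tubes are convex. Therefore the solutions form a holomorphic vector bundle
${\rm Sol}$ over the connected set $\{e\in\C^r,\ |q|<1\}$. The operators
$T_\nu$ and $\rad(S_j[z])$ act on it by commuting holomorphic endomorphisms.
The trace in $\pi$ of the monodromy of
$\partial_z+p_{-1}+\sum\rad(S_j[z])p_j$ is thus a holomorphic endomorphism $Z$
of ${\rm Sol}$, given by the convergent series (17). It suffices to prove that
$Z=\sum n_\nu T_\nu$ modulo $q^N$, for every $e$ and $N$.

Let ${\rm Sol}_N$ be the finite-dimensional space of solutions modulo $q^N$.
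Write a solution as $\sum_{n<N}y_0^n\Phi_n(x)$. By (21), the $\Phi_n$ satisfy
an integrable system in the derivations $y_i\,\partial/\partial y_i$,
$1\le i\le r$, with coefficients holomorphic at $y_1=\dots=y_r=0$. Such a
system has a regular singularity. Its solutions are finite sums of terms
$e^{\lambda(x)}\times(\mbox{polynomial in }x)\times
(\mbox{convergent series in }y_1,\dots,y_r)$ ([19], Appendix). By Lemma 1, for
$\psi\in{\rm Sol}_N$ and $u\in\U$ we therefore have a unique expansion
\be
\rad(u)\psi=\sum_{n<N}\sum_\lambda y_0^n\,e^{\lambda(x)}\,
\varphi^\psi_{n,\lambda}(u).
\ee
The $\varphi^\psi_{n,\lambda}(u)$ are $V$-valued polynomials in $x$. Their
degrees are bounded, and $\lambda$ runs over finitely many sets
$\lambda_0-\sum\Z_{\ge0}\alpha_i$, both independently of $u$.

Fix $n$ and $\lambda$. We regard $\varphi^\psi=\varphi^\psi_{n,\lambda}$ as a
vector of the $\U$-module ${\rm Hom}(\U,V\otimes\C[\a])$, with the action
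$(X\varphi)(u)=\varphi(uX)$. By (6), $\m$ kills $\varphi^\psi$, and $h\in\a$
acts on it as $(\lambda+n\tilde\alpha)(h)+\partial_h$. By property 2 of Lemma
1, almost all weight spaces of $U(\hat\n^+_R)$ kill $\varphi^\psi$. Since
$U(\hat\n^+)=U(\hat\n_R^+)\,U(\hat\n^+\cap\m)$, the vector $\varphi^\psi$ is
admissible. The formula for the action of $\h$ gives
\[
e^{2\pi i\nu}\varphi^\psi=\varphi^{T_\nu\psi}.
\]
By (9), the mapping $\psi\mapsto\varphi^\psi$ intertwines $\rad(S_{j,m})$ with
$S_{j,m}$. For $m>0$ the operator $\rad(S_{j,m})$ is divisible by $y_0^m$, so
only finitely many terms of (17) survive on ${\rm Sol}_N$. Hence
$Z_\pi\varphi^\psi=\varphi^{Z\psi}$.

Proposition 1 now gives $\varphi^{Z\psi}=\sum n_\nu\varphi^{T_\nu\psi}$. Putting
$u=1$, we see that $Z\psi$ and $\sum n_\nu T_\nu\psi$ have the same expansion
(22). They are therefore equal. $\square$

{\bf Corollary 1.} {\em If a joint eigenfunction with eigenvalue $E$ is a Bloch
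function in ${\cal T}_\omega$, then its multiplier is conjugate in $G^\vee$ to
the semisimple part of $M_\omega(E)$. Every nonzero joint eigenspace contains a
Bloch function.}

{\bf Proof.} By (20), $\tr_\pi\mu=\tr_\pi M_\omega(E)$ for all $\pi$, and
characters separate semisimple classes. The eigenspace is finite-dimensional by
(21), and the $T_\nu$ commute. $\square$

For split spaces ($\a=\h$, all $m_\alpha=1$) the converse also holds.

{\bf Corollary 2.} {\em Let $R$ be any reduced irreducible root system, and let}
\[
H=-\frac12\Delta-\frac12\sum_{\alpha\in R_+}|\alpha|^2\,\wp(2\alpha(x)).
\]
{\em For each character $E$ of $\tilde S$, the joint eigenfunctions in
${\cal T}_\omega$ form a space of dimension $|W|$. The multipliers in it,
counted with multiplicity, are $w\mu$, $w\in W$, where $\mu\in T^\vee$ is
conjugate to the semisimple part of $M_\omega(E)$. In particular, a Bloch
eigenfunction with given eigenvalue and multiplier exists if and only if the
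multiplier is conjugate to this semisimple part.}

{\bf Proof.} Take $I_j=\rad(S_{j,0})$. After conjugation by $\xi$ they generate
$\tilde S$, by the proof of Theorem 1, and ${\rm Sol}$ has rank $|W|$. By
property 2 of Lemma 1, the value of $I_j$ at $y=0$ is given by the eigenvalue
of $S_{j,0}$ on a highest weight vector. By (12), this is a basic
$W$-invariant polynomial in $\partial+\rho$. So for $q=0$ and generic $e$ the
exponents of the solutions are $w\lambda-\rho$, and the $|W|$ multipliers are
distinct. They stay distinct nearby, and by Corollary 1 they fill the orbit
$W\mu$. Thus on an open set
\[
\tr(T_\nu|{\rm Sol})=\sum_{w\in W}(w\mu)(\nu),\qquad\nu\in Q^\vee .
\]
The right side is a linear combination of the functions $\tr_\pi M_\omega$.
Both sides are holomorphic in $(e,q)$, so they agree everywhere. These traces
determine the multipliers. $\square$

Let now $\delta$ be real and $x$ purely imaginary, in the spherical case. Then
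$-H$ is the Hamiltonian of [1] for a particle in the Weyl alcove. By a
{\em bound state} we mean a joint eigenfunction $\xi\psi$ of $\A$ such that
$\psi$ is analytic for all imaginary $x$ and invariant under the reflections in
the walls $\alpha(x)\in\pi i\Z$.

{\bf Corollary 3.} {\em If $E$ is the eigenvalue of a bound state, then
$M_{2\pi i}(E)$ is unipotent.}

{\bf Proof.} If a root $\varepsilon$ of $\g$ restricts to $\alpha\in R$, then
$|\varepsilon|^2/|\alpha|^2$ is $1$, $2$ or $4$, and in the last case
$2\alpha\in R$. So $2\bar\nu$ lies in the coroot lattice of $R$, and $\psi$ is
invariant under translation by $2\pi i\bar\nu$. It extends holomorphically to
small $\re x$, and then to the tube by (21). Thus $\xi\psi$ is a Bloch function
with multiplier $1$. $\square$

This quantization condition is necessary. We do not claim that it is
sufficient.

\section{Explicit Form of the Equations}

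Given the vectors $S_j$, formulas (11) and (15) produce the oper in finitely
many steps.

{\bf a) The quadratic term.} In the spherical case, take
$S=\frac12\sum J_{a,-1}J^a_{-1}$. The only terms of (15) that depend on $z$
after taking the residue are those with $(\theta J_a,J^a)$. The corresponding
coefficient is
\be
L(z)=-H+\tfrac12(\dim\k-\dim\mathfrak p)\,\wp(2z)+{\rm const}.
\ee
For $SL(2,\R)/SO(2)$ the oper is $\phi''=2L\phi$. This is again the Lam\'e
equation $H\Psi=E\Psi$, in agreement with Theorem 2.

{\bf b) The space $SL(3,\R)/SO(3)$.} The cubic vector $S_2$ is odd under
$\theta$. Formula (15) is invariant under $X(z)\to-(\theta X)(-z)$, so $L_2(z)$
is even. The coefficients of its double poles are elements of $\tilde S$ of
order at most one, hence constants. They vanish by homogeneity under
$(z,x)\to(-z,-x)$. So $L_2$ does not depend on $z$, and the three-body problem
is governed by the equation
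\be
\phi'''+\big(3\wp(2z)+E_2\big)\phi'+\big(3\wp'(2z)+E_3\big)\phi=0,
\ee
where $E_2,E_3$ are the eigenvalues of suitably normalized integrals of orders
two and three.

{\bf c) Root systems $A_{n-1}$ and $BC_n$ with arbitrary couplings.} For
$k\in\C$ let $F_k$ be the space of functions $(t_1\cdots t_n)^{k-1}f(t)$, where
$f$ is a Laurent polynomial of degree zero. The algebra $gl_n$ acts on it by
$E_{ij}=t_i\partial_j-(k-1)\delta_{ij}$. Its zero weight space is a line.

For $\g=sl_n\oplus sl_n$, $\k=sl_n$, $V_0=F_k$, and the other $V_i$ trivial,
(3) is the system $A_{n-1}$ with $g_\alpha^2$ replaced by
$\frac12k(k-1)|\alpha|^2$, as in [12].

For $\g=sl_{2n}$, $\k=s(gl_n\oplus gl_n)$, let $V_i$ be the character
$l_i\tr$ of the first summand, tensored with $F_k$ when $i=0$. In the
coordinates $u_i=2x_i$ the potential in (3) takes the form
\[
g^2\sum_{i<j}\big(\wp(u_i-u_j)+\wp(u_i+u_j)\big)
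+\sum_i\sum_{j=0}^3g_j^2\,\wp(u_i+c_j).
\]
Here $g^2$ is a nonzero multiple of $k(k-1)$, and the $g_j^2$ are nonconstant
affine functions of the squares of four independent forms
$l_0\pm l_1\pm l_2\pm l_3$. So all five constants are arbitrary.

In both cases $W$ is represented by automorphisms that preserve the $V_i$. Hence
assertion 3 of Theorem 1 holds with the same proof, and $\A=\tilde S$.

{\bf d) Exceptional root systems.} The table lists the spaces with an
exceptional root system, omitting the complex groups, for which the potential
vanishes. The last column gives the type of the oper.

\bigskip
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
Space & $R$ & $g^2_\alpha/|\alpha|^2$, long & $g^2_\alpha/|\alpha|^2$, short &
$G^\vee$\\
\hline
$G$ & $G_2$ & $-1/8$ & $-1/8$ & $G_2$\\
$FI$ & $F_4$ & $-1/8$ & $-1/8$ & $F_4$\\
$EII$ & $F_4$ & $-1/8$ & $0$ & $E_6$\\
$EVI$ & $F_4$ & $-1/8$ & $1$ & $E_7$\\
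$EIX$ & $F_4$ & $-1/8$ & $6$ & $E_8$\\
$EI$ & $E_6$ & $-1/8$ & & $E_6$\\
$EV$ & $E_7$ & $-1/8$ & & $E_7$\\
$EVIII$ & $E_8$ & $-1/8$ & & $E_8$\\
\hline
\end{tabular}
\end{center}

\end{document}
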